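\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{{\rm GL}}
\newcommand{\dcb}{\mathcal{D}_c^b}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
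\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bnu}{{\boldsymbol{\nu}}}
\newcommand{\oG}{\overline{G}}
\newcommand{\oT}{\overline{T}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\act}{{\rm act}}
\newcommand{\Ind}{{\rm Ind}}

\begin{document}

\title{Exactness of the exotic Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over $\overline{\F}_q$ and let $\rho^\flat$ be a representation of its dual group. Laumon and Letellier showed that the kernel of the associated exotic Fourier operator is the characteristic function of a perverse sheaf on $G$. We prove that convolution with this sheaf is exact for the perverse $t$-structure, for every $G$, every $\rho^\flat$ and in every characteristic. This is the exactness conjecture of Braverman and Kazhdan for $\ell$-adic sheaves. The resulting Fourier transform is faithful, and it is involutive modulo an explicit Serre subcategory. More generally, we compute the perverse amplitude of convolution with any conjugation equivariant complex on $G$.
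\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $k=\overline{\F}_q$, let $B=TU$ be a Borel subgroup and let $W$ be the Weyl group of $T$. Put $r=\dim T$ and $d=\dim U$. We fix a non-trivial additive character $\psi$ of $\F_q$ and a representation $\rho^\flat:G^\flat\rightarrow\GL_n$ of the dual group. The weights $\lambda_1,\dots,\lambda_n$ of $\rho^\flat$ are cocharacters of $T$, and their product is a morphism $\rho:\Gm^n\rightarrow T$.

When these data are defined over $\F_q$, Braverman and Kazhdan \cite{BK1} attach to them a class function $\phi^G_\rho$ on $G(\F_q)$ and the \emph{exotic Fourier operator}
$$
{\bf F}^G_\rho(f)(x)=\sum_{y\in G(\F_q)}\phi^G_\rho(xy)f(y).
$$
The main theorem of Laumon and Letellier \cite[Theorem 1.0.2]{LL} says that $\phi^G_\rho$ is, up to sign, the characteristic function of the perverse sheaf
$$
\Phi^G_\rho=\Ind_T^G(\Phi^T_\rho)^W,\hspace{1cm}\Phi^T_\rho=\rho_!\,{\rm Tr}^*\calL_\psi[n]
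$$
(see \S\ref{kernel} for the action of $W$). So ${\bf F}^G_\rho$ is induced, up to sign, by the functor
$$
\calF^G_{\rho,\psi}:\dcb(G)\rightarrow\dcb(G),\hspace{1cm}K\mapsto\Phi^G_\rho\star\iota^*K,
$$
where $\iota(g)=g^{-1}$ and $\star$ is convolution with compact support. That theorem concerns alternating sums of traces, and leaves open the degrees in which $\calF^G_{\rho,\psi}(K)$ lives. Here we lift it to the abelian category $\calM(G)$ of perverse sheaves.

\bigskip

{\bf Exactness}

\bigskip

\noindent Our first result holds with no condition on $G$, on $\rho^\flat$ or on the characteristic.

\begin{theorem}\label{exact}
The functor $\calF^G_{\rho,\psi}$ restricts to an exact and faithful functor $\calM(G)\rightarrow\calM(G)$. More generally, $K\mapsto\Phi^G_\rho\star K$ is $t$-exact on $\dcb(V)$ for every $G$-variety $V$.
\end{theorem}

Exactness was conjectured by Braverman and Kazhdan \cite[Conjecture 1.8]{BK2}, under a positivity assumption on $\rho^\flat$. Their conjecture also covers convolution without support, and that half follows by duality (Corollary \ref{star}). The theorem gives a Fourier transform on $\calM([G/G])$ for every $G$. In \cite{LL} such a transform is proposed for groups of type $A$ with connected center.

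Exactness implies square root cancellation for the operator ${\bf F}^G_\rho$, in the style of Katz and Laumon \cite{KL}. Give $\Phi^G_\rho$ the Weil structure of \cite[\S 6.3]{LL}, and let $\phi_e$ be its characteristic function over $\F_{q^e}$. Up to sign, this is the exotic kernel of $G(\F_{q^e})$.

\begin{corollary}\label{sums}
Let $V\subset G$ be a subvariety of dimension $v$ defined over $\F_q$. There are a constant $C$ and closed subsets $Z_1\supset Z_2\supset\cdots$ of $G$, with ${\rm codim}\,Z_j\geq j$, such that
$$
\Big|\sum_{y\in V(\F_{q^e})}\phi_e(xy)\Big|\leq C\,q^{e(v+n-r+j)/2}
$$
for all $e\geq1$, all $j\geq0$ and all $x\in G(\F_{q^e})$ outside $Z_{j+1}$.
\end{corollary}

\bigskip

{\bf The inversion formula}

\bigskip

\noindent The functor $\calF^G_{\rho,\psi}$ need not be an equivalence, even for $G=\Gm$ (Remark \ref{sharp}), but we can say what has to be discarded. Call a Kummer local system $\calL_\chi$ on $T$ \emph{$\rho$-regular} if $\lambda_i^*\calL_\chi$ is non-trivial whenever $\lambda_i\neq0$. Call $K\in\dcb(G)$ \emph{$\rho$-negligible} if
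\begin{equation}\label{integral}
R\Gamma_c\big(B,(b\mapsto xby)^*K\otimes\calL_\chi\big)=0\quad\text{for all }x,y\in G
\end{equation}
for every $\rho$-regular $\chi$. Here $\calL_\chi$ is pulled back along $B\rightarrow T$.

\begin{theorem}\label{inversion}
The $\rho$-negligible perverse sheaves form a Serre subcategory $\calN_\rho$ of $\calM(G)$. The functors $\calF^G_{\rho,\psi}$ and $\calF^G_{\rho,\overline\psi}$ preserve $\calN_\rho$ and induce mutually inverse auto-equivalences of $\calM(G)/\calN_\rho$.
\end{theorem}

For $G=\Gm$ this is familiar from Katz's theory of middle convolution \cite{K}.

\bigskip

{\bf Convolution with an equivariant complex}

\bigskip

\noindent We deduce exactness from a necessary and sufficient condition, which applies to any kernel that is invariant under conjugation. Write the big cell as $Bw_0B\simeq U\times T\times U$. Pull $\calL_\chi[\dim G]$ back to it, and let $\Delta_\chi\in\calM(G)$ be the extension by zero.

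\begin{theorem}\label{criterion}
Let $\Phi\in\dcb(G)$ be invariant under conjugation and let $a\leq b$ be integers. The following assertions are equivalent.

\noindent (1) For every $G$-variety $V$ and every $K\in\calM(V)$, the perverse cohomology of $\Phi\star K$ lies in degrees $[a,b]$.

\noindent (2) The same holds for $V=G$.

\noindent (3) $\Phi\in{}^p\calD^{\geq a}$, and $\Phi\star\Delta_\chi\in{}^p\calD^{\leq b}$ for every $\chi$.
\end{theorem}

The lower bound is Artin's vanishing theorem, so the content lies in the upper bound. On a torus it follows from the exactness and conservativity of the Mellin transform of Gabber and Loeser \cite{GL}. Our main tool is an analogue of their theorem for $G$ (Theorem \ref{horo}). We integrate a perverse sheaf against the translates of local systems on the big cell, and show that the result becomes perverse as the unipotent part of the monodromy grows. The proof stratifies the wonderful compactification by Borel orbits. Intertwining functors move each of these to an orbit near which the geometry is toric.

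\bigskip

Braverman and Kazhdan obtained exactness for tori and for the standard representation of $\GL_n$ \cite[Proposition 4.3, \S 1.8]{BK2}. For $D$-modules in characteristic zero, Chen \cite{C1} proved it on admissible modules, and Gannon and Ginzburg \cite{GG} proved it on all modules when $\rho^\flat$ has no zero weight. The proof in \cite{GG} writes convolution as a tensor product over the center of the enveloping algebra, a formula with no $\ell$-adic analogue. Its authors suggest that comparison theorems might give the $\ell$-adic case. We know of no such proof, and we do not use $D$-modules.

Theorems \ref{exact} and \ref{inversion} rely on the vanishing theorem for $\Phi^G_\rho$, recalled as Theorem \ref{vanishing}. It is due to Cheng and Ng\^o \cite{CN} for $\GL_n$ and to Chen \cite{C2} outside finitely many characteristics. In every characteristic it comes from the preprints of Bezrukavnikov, Ionov, Tolmachov and Varshavsky \cite{BITV} and of Bezrukavnikov and Deshpande \cite{BD}. Theorems \ref{criterion} and \ref{horo} do not depend on it.

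The closest precedent for Theorem \ref{horo} is the exactness, on character sheaves, of the horocycle transform composed with the long intertwining functor \cite{BFO,CY,GIT}. The idea of studying this composite at the boundary of the group comes from those papers. Our theorem applies to all perverse sheaves, but it includes a projection to monodromic objects, so we do not claim the related conjecture of \cite[\S 6]{BY}.

\section{Reminders and notations}

All varieties are over $k$ and all sheaves have coefficients in $\Q$, with $\ell\nmid q$. Tate twists are omitted. We write $N$ for the normalizer of $T$, $l$ for the length function, $w_0$ for the longest element of $W$, and $\dot w\in N$ for a fixed lift of $w\in W$.

\subsection{Perverse sheaves and inductive systems}\label{systems}

From now on $\calD^{\leq a}$, $\calD^{\geq a}$ and $\pH^i$ refer to the perverse $t$-structure. We use the following facts from \cite[\S 4]{BBD}. If $f$ is affine, then $f_*$ is right $t$-exact and $f_!$ is left $t$-exact (Artin's theorem). If the fibers of $f$ have dimension at most $e$, then $f_!$ sends $\calD^{\leq0}$ to $\calD^{\leq e}$. If $f$ is smooth and surjective of relative dimension $e$, then $f^*[e]$ is $t$-exact and faithful on perverse sheaves.

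For a $G$-variety $V$ we put $\Phi\star K=\act_!(\Phi\boxtimes K)$, where $\act:G\times V\rightarrow V$ is the action. A complex $\Phi$ on $G$ is \emph{invariant} if its pull-backs along conjugation and along the second projection $G\times G\rightarrow G$ are isomorphic. Then $\Phi\star K\simeq K\star\Phi$, functorially in $K\in\dcb(G)$, and likewise with parameters.

A \emph{system} on $V$ is an inductive system $M_\bullet$ in $\dcb(V)$, indexed by a power of $\mathbb{N}$, whose perverse cohomology lies in a fixed finite range of degrees. We regard $\pH^i(M_\bullet)$ as an ind-object of $\calM(V)$. It is zero if and only if each $\pH^i(M_m)$ is killed by some transition map. We write $M_\bullet\in\calD^{\leq a}$ if $\pH^i(M_\bullet)=0$ for all $i>a$.

The triangles that we apply to systems are functorial, so they give long exact sequences of ind-objects. Similarly, a triangulated functor $\Theta$ gives a spectral sequence
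\begin{equation}\label{ss}
\pH^s\big(\Theta\,\pH^t(M_\bullet)\big)\Longrightarrow\pH^{s+t}(\Theta M_\bullet).
\end{equation}
Hence the condition $M_\bullet\in\calD^{\leq a}$ is preserved by extensions and by right $t$-exact functors.

\subsection{Local systems on tori}\label{tori}

Let $\chi$ run over the continuous $\Q$-valued characters of the tame fundamental group of $T$, and let $\calL_\chi$ be the corresponding Kummer local system. We need the following result of Laumon.

\begin{theorem}[{\cite[Proposition 3.4.6]{GL}}]\label{mellin}
If $M\in\dcb(T)$ and $R\Gamma_c(T,M\otimes\calL_\chi)=0$ for all $\chi$, then $M=0$.
\end{theorem}

The tame fundamental group acts by translation on $X_*(T)\otimes\Q$, and so on the polynomial functions of degree $<m$ on this space. Let $\calL_{\chi,m}$ be the tensor product of the resulting local system with $\calL_\chi$. Then $\calL_\chi=\calL_{\chi,1}\subset\calL_{\chi,2}\subset\cdots$, and each successive quotient is a sum of copies of $\calL_\chi$. For $T=\Gm$ and $\chi=1$ we get the unipotent Jordan blocks $J_m$. Two properties are clear from the definition.

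(a) If $f_1,\dots,f_r$ is a basis of $X^*(T)$, then the systems $\calL_{\chi,m}$ and $\calL_\chi\otimes\bigotimes_if_i^*J_{m_i}$ define the same ind-object.

(b) If $\sigma:T\rightarrow T'$ is an isogeny followed by a translation, then $\sigma^*\calL_{\chi',\bullet}\simeq\calL_{\chi,\bullet}$ for some $\chi$, and every $\chi$ arises in this way.

\subsection{Intertwining functors}\label{inter}

Put $Y=G/U$ and let $\pi:G\rightarrow Y$ be the projection. Let $S$ be a variety of parameters. The torus $T$ acts on $Y\times S$ through right translations on $Y$. A complex $M$ on $Y\times S$ is \emph{$\chi$-equivariant} if $\act^*M\simeq M\boxtimes\calL_\chi$. It is \emph{monodromic} if it is a successive extension of $\chi$-equivariant complexes, for various $\chi$.

A subquotient of a $\chi$-equivariant perverse sheaf is $\chi$-equivariant \cite[4.2.6]{BBD}. So each perverse cohomology sheaf of a monodromic complex is a successive extension of equivariant perverse sheaves.

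For $\nu\in N$, the two projections $p_1,p_2$ from
$$
Y_\nu=\{(xU,yU)\in Y\times Y\,|\,x^{-1}y\in U\nu U\}
$$
to $Y$ are bundles of affine spaces of dimension $l(\nu)$. Define two endofunctors of $\dcb(Y\times S)$ by
$$
R^!_\nu=p_{1!}\,p_2^*[l(\nu)],\hspace{1cm}R^*_\nu=p_{1*}\,p_2^![-l(\nu)].
$$
They preserve monodromic complexes, and $R^*_\nu$ is right $t$-exact by Artin's theorem. If $l(\nu\nu')=l(\nu)+l(\nu')$, then $R^!_\nu R^!_{\nu'}\simeq R^!_{\nu\nu'}$ and $R^*_\nu R^*_{\nu'}\simeq R^*_{\nu\nu'}$. The next result goes back to Beilinson and Bernstein \cite{BB}. Appendix A contains a proof in our setting.

\begin{proposition}\label{invert}
On monodromic complexes, $R^!_\nu$ and $R^*_{\nu^{-1}}$ are mutually inverse equivalences.
\end{proposition}

The functor $R^!_\nu$ commutes with left convolution, with $f^*$ and $f_!$ for a morphism $f$ of parameter varieties, and with tensoring by a complex on $S$. By the proposition, so does $R^*_\nu$ on monodromic complexes.

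Let $\delta_\chi\in\calM(Y)$ be the sheaf $\calL_\chi[r]$ on $B/U=T$. The objects $R^!_\nu\delta_\chi$ are the extensions by zero of the perverse Kummer systems on the cells $BwB/U$. For $M\in\dcb(Y\times S)$ and $Q\in\dcb(Y)$, put
$$
M\circ Q=(\pi^*M\star Q)[2d]\in\dcb(Y\times S).
$$
Then $M\circ\delta_\chi\simeq\pr_!(\act^*M\otimes\calL_\chi^{-1})[r]$, where $\pr$ forgets the variable in $T$. Therefore
\begin{align}
&M\circ\delta_\chi\in\calD^{\leq r}&&\text{if }M\in\calD^{\leq0},\label{circ1}\\
&M\circ\delta_\chi\simeq M\otimes R\Gamma_c(T,\Q)[r]&&\text{if $M$ is $\chi$-equivariant.}\label{circ2}
\end{align}
In the second case $M[-r]$ is a direct summand of $M\circ\delta_\chi$.

We also apply these constructions to the group $\bG=G\times G$, with $\bB=B\times B$, $\bU=U\times U$ and $\bY=Y\times Y$. This group acts on $G$ by $(x,y)\cdot g=xgy^{-1}$.

\subsection{The wonderful compactification}\label{wonderful}

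Suppose that $G=G_{\rm ad}\times\Gm^s$ with $G_{\rm ad}$ adjoint. Let $\oG$ be the product of the wonderful compactification of $G_{\rm ad}$ with $(\mathbb{P}^1)^s$. It is a smooth projective $\bG$-variety. The following facts hold in every characteristic, see \cite[\S 6.1]{BrK} and \cite[\S 1]{Sp}.

(W1) The isomorphism $U\times T\times U\rightarrow Bw_0B$, $(u,t,u')\mapsto u\dot w_0tu'$, extends to an isomorphism from $U\times\oT\times U$ onto a $\bB$-stable open subset $\oG{}^0$ of $\oG$. Here $\oT\simeq\mathbb{A}^{r-s}\times(\mathbb{P}^1)^s$ is a toric variety for $T$. For each $\bG$-orbit $Z$, the set $O_Z=Z\cap\oG{}^0$ is the open $\bB$-orbit of $Z$, and it is the preimage of a $T$-orbit of $\oT$.

(W2) If $s=0$, each $\bG$-orbit has the form $Z=\bG\times^{P_1\times P_2}Z_0$. Here $P_1$ and $P_2$ are parabolic subgroups containing $B$, both with adjoint quotient $Z_0$, and they act on $Z_0$ by left and right translations respectively. The two images of $B$ in $Z_0$ are the same Borel subgroup $O_0$.

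\section{Preliminaries}

\subsection{Costalks along a boundary}

The next lemma is a local form of the exactness theorem of \cite{GL}. See \cite{LMW} for a complex analytic counterpart.

\begin{lemma}\label{boundary}
Let $f_1,\dots,f_e$ be regular functions on a variety $V$. Let $j:V^\circ\rightarrow V$ be the open subset where none of them vanishes, and $i:V_e\rightarrow V$ the closed subset where all of them vanish. If $P\in\calD^{\leq0}(V^\circ)$, then the system
$$
i^!j_!\big(P\otimes f_1^*J_{m_1}\otimes\cdots\otimes f_e^*J_{m_e}\big)
$$
lies in $\calD^{\leq0}$.
\end{lemma}

\begin{proof}
First take one function $f$ and a perverse sheaf $P$. Let $\Psi$ be the perverse sheaf of unipotent nearby cycles of $P$, and $\theta$ the logarithm of its monodromy. The complex $i^*j_*(P\otimes f^*J_m)$ is the cone of the logarithm of the monodromy on $\Psi\otimes J_m$ \cite{Be}. So it lies in $\calD^{\leq0}$, its $\pH^0$ is $\Psi/\theta^m\Psi$, and the transition map from $m$ to $m'$ is $(-\theta)^{m'-m}$. As $\theta$ is nilpotent,
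\begin{equation}\label{beil}
i^*j_*(P\otimes f^*J_\bullet)\in\calD^{\leq-1}.
\end{equation}
By (\ref{ss}), this remains true if $P$ is replaced by a system in $\calD^{\leq0}$ whose indices are independent of $m$.

In general, put $V_h=\{f_1=\cdots=f_h=0\}$. Let $M^h$ be the $!$-restriction to $V_h$ of the system $M^0=j_!(P\otimes\bigotimes_tf_t^*J_{m_t})$. We show by induction on $h$ that $M^h\in\calD^{\leq0}$. This is clear for $h=0$.

Let $i_h$ and $j_h$ be the inclusions of $V_h$ and of its complement in $V_{h-1}$. Since $f_h^*J_{m_h}$ is a local system where $f_h\neq0$, we have $j_h^*M^{h-1}=P'\otimes f_h^*J_{m_h}$, for a system $P'$ indexed by the $m_t$ with $t\neq h$. The transition maps of $J_\bullet$ are injective, so the induction hypothesis gives $P'\in\calD^{\leq0}$. In the distinguished triangle
$$
M^h\longrightarrow i_h^*M^{h-1}\longrightarrow i_h^*j_{h*}j_h^*M^{h-1}\longrightarrow
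$$
the second term lies in $\calD^{\leq0}$, and the third lies in $\calD^{\leq-1}$ by (\ref{beil}). Hence $M^h\in\calD^{\leq0}$.
\end{proof}

\subsection{Raising Borel orbits}\label{raising}

Let $V$ be either $G$ or $\oG$. For a $\bB$-stable subvariety $O$ of $V$, put
$$
\Sigma_O=\{(\bx\bU,z)\in\bY\times V\,|\,\bx^{-1}z\in O\},
$$
and denote its inclusion by $i_O$. Everything in this subsection remains valid after taking the product with a further variety $X$, which we omit from the notation.

Let $O$ and $O'$ be $\bB$-orbits. We say that $u\in W\times W$ \emph{raises} $O$ to $O'$ if the action induces a bijection $\bB u\bB\times^{\bB}O\rightarrow O'$. Such a map is an equivariant bijection between homogeneous spaces, so it is a universal homeomorphism. For example, $(u_1,u_2)$ raises $BwB$ to $Bu_1wu_2^{-1}B$ when the three lengths add up.

\begin{lemma}\label{orbits}
Let $Z$ be a $\bG$-orbit in $\oG$. Each $\bB$-orbit in $Z$ is raised to $O_Z$ by some element of $W\times W$.
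\end{lemma}

\begin{proof}
The factor $(\mathbb{P}^1)^s$ plays no role, so we may use (W2). Let $W_2$ be the Weyl group of $P_2$ and $w_2$ its longest element. Let $W^2$ be the set of minimal representatives of $W/W_2$.

The Bruhat decompositions of $Z_0$, $G/P_1$ and $G/P_2$ show that the $\bB$-orbits in $Z$ are the sets $O_v=\bB v\bB\cdot O_0$ with $v\in W\times W^2$, and that $v$ raises $O_0$ to $O_v$. The open orbit corresponds to $v^0=(w_0,w_0w_2)$. For every $v\in W\times W^2$ we have $l(v^0v^{-1})+l(v)=l(v^0)$. Hence $v^0v^{-1}$ raises $O_v$ to $O_Z$.
\end{proof}

Suppose that $u$ raises $O$ to $O'$, and let $\bnu\in N\times N$ be a lift of $u$. Consider
$$
\Gamma=\{(\by\bU,\bx\bU,z)\,|\,\by^{-1}\bx\in\bU\bnu\bU,\ \bx^{-1}z\in O\}.
$$
Forgetting $\bx$ gives a universal homeomorphism $\Gamma\rightarrow\Sigma_{O'}$, which we use to identify sheaves on these two varieties. Forgetting $\by$ gives a bundle of affine spaces $\kappa:\Gamma\rightarrow\Sigma_O$ of dimension $l(u)$, which does not change $z$. Base change gives
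\begin{equation}\label{raise}
R^*_\bnu\,i_{O*}\simeq i_{O'*}\,\kappa^*[l(u)],\hspace{1cm}i_O^!\,R^*_{\bnu^{-1}}\simeq\kappa_*\,i_{O'}^![-l(u)].
\end{equation}
Call a complex $C$ on $\Sigma_{O'}$ \emph{constant along $\kappa$} if $\kappa^*\kappa_*C\rightarrow C$ is an isomorphism. This holds for every pull-back by $\kappa$. The condition is local over $V$ and stable under extensions.

\begin{lemma}\label{costalk}
Let $M$ be a monodromic complex on $\bY\times V$. If $i_{O'}^!R^!_\bnu M$ is constant along $\kappa$, then
$$
i_{O'}^!R^!_\bnu M\simeq\kappa^*i_O^!M[l(u)],
$$
functorially in $M$.
\end{lemma}

\begin{proof}
By Proposition \ref{invert} and (\ref{raise}), we have $i_O^!M\simeq i_O^!R^*_{\bnu^{-1}}R^!_\bnu M\simeq\kappa_*i_{O'}^!R^!_\bnu M[-l(u)]$. Now apply $\kappa^*$.
\end{proof}

\section{The horocycle transform}

\subsection{Definition and statement}

For $O=BwB$ we abbreviate $\Sigma_O$ and $i_O$ to $\Sigma_w$ and $i_w$. Define $\tau_w:\Sigma_w\rightarrow T$ by $\bx^{-1}g\in U\dot w\,\tau_w(\bx\bU,g)\,U$. If $L$ is a successive extension of Kummer systems on $T$, put
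$$
\nabla_{w,L}=i_{w*}\,\tau_w^*L\,[\dim\Sigma_w-\dim G].
$$
This is a monodromic complex on $\bY\times G$.

Suppose that $u=(u_1,u_2)$ raises $BwB$ to $Bw'B$, and let $\bnu=(\nu_1,\nu_2)$ lift $u$. Then $\tau_{w'}=\sigma\circ\tau_w\circ\kappa$ on $\Gamma$, where $\sigma$ is defined by $\nu_1\dot wt\nu_2^{-1}=\dot w'\sigma(t)$. This map $\sigma$ is an element of $W$ followed by a translation. By (\ref{raise}),
\begin{equation}\label{nabla}
R^*_\bnu\nabla_{w,L}\simeq\nabla_{w',\sigma_*L}.
\end{equation}

Let $X$ be any variety and let $p:\bY\times G\times X\rightarrow\bY\times X$ be the projection. For $K\in\dcb(G\times X)$ we define, omitting the evident pull-backs,
$$
\calA_L(K)=p_!(\nabla_{w_0,L}\otimes K),\hspace{1cm}\HH^i_\chi(K)=\pH^i\big(\calA_{\calL_{\chi,\bullet}}(K)\big).
$$
We write $\calA_\chi$ for $\calA_{\calL_\chi}$. The $\HH^i_\chi$ form a cohomological functor with values in the ind-objects of $\calM(\bY\times X)$.

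Let $G$ act on $\bY\times X$ through the first factor $Y$. The change of variables $g\mapsto hg$ gives
\begin{equation}\label{commute}
\calA_L(\Phi\star K)\simeq\Phi\star\calA_L(K)
\end{equation}
for all $\Phi\in\dcb(G)$, functorially in $L$.

\begin{theorem}\label{horo}
(1) If $K$ is perverse, then $\HH^i_\chi(K)=0$ for all $i\neq0$. Hence $\HH^0_\chi$ is exact on $\calM(G\times X)$, and $\HH^i_\chi(K)\simeq\HH^0_\chi(\pH^iK)$ for every complex $K$.

\noindent (2) For given $\chi$ and $K\in\dcb(G\times X)$, the following are equivalent:

(i) $\HH^i_\chi(K)=0$ for all $i$;

(ii) $\calA_\chi(K)=0$;

(iii) the restriction of $K$ to each $G\times\{\xi\}$, $\xi\in X$, satisfies (\ref{integral}).

\noindent (3) If these conditions hold for every $\chi$, then $K=0$.
\end{theorem}

\subsection{Kernels on the big cell}

\begin{lemma}\label{bigcell}
Let $\bnu\in N\times N$. The restriction to $\Sigma_{w_0}$ of the system $R^!_\bnu\nabla_{w_0,\calL_{\chi,\bullet}}$ is either termwise zero, or isomorphic to $\tau_{w_0}^*\calL_{\chi',\bullet}[\dim\bY]$ for some $\chi'$.
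\end{lemma}

\begin{proof}
Write $\bnu=(\nu_1,\nu_2)$, with image $(u_1,u_2)$ in $W\times W$. Put $w=u_1w_0$ and $w'=w_0u_2$. The element $(u_1^{-1},1)$ raises $BwB$ to the big cell. By (\ref{nabla}) and Proposition \ref{invert}, we get $R^!_{(\nu_1,1)}\nabla_{w_0,L}\simeq\nabla_{w,L_1}$, where $L_1$ is the transform of $L$ by a translation. So
$$
R^!_\bnu\nabla_{w_0,L}\simeq R^!_{(1,\nu_2)}\nabla_{w,L_1}.
$$
Let $C$ be the restriction of this complex to the open subset $\Sigma_{w_0}$.

The element $(1,u_2)$ raises $Bw'B$ to the big cell. Let $\kappa$ be the corresponding bundle. The complex $C$ is equivariant for the diagonal action of $\bG$, and $(\bx,t)\mapsto(\bx\bU,\bx\cdot\dot w_0t)$ is an isomorphism $\bG\times T\rightarrow\Sigma_{w_0}$. So $C$ is a pull-back by $\tau_{w_0}$. As $\tau_{w_0}=\sigma\circ\tau_{w'}\circ\kappa$, it is constant along $\kappa$, and Lemma \ref{costalk} gives
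$$
C\simeq\kappa^*i_{w'}^!\nabla_{w,L_1}[l(u_2)].
$$
This is zero if $w'\neq w$. If $w'=w$, it is $\tau_{w_0}^*\sigma_*L_1[\dim\bY]$. All these isomorphisms are functorial in $L$, and we conclude by \S\ref{tori}(b).
\end{proof}

\subsection{Exactness}

\begin{proof}[Proof of Theorem \ref{horo}(1)]
Let $K$ be perverse.

\medskip

\emph{Step 1: negative degrees.} Let $\nabla'$ be the $*$-extension of $L[\dim G]$ from the big cell to $G$. It is perverse, since the big cell is affine. The map
$$
\bG\times G\times X\rightarrow G\times(G\times X),\hspace{1cm}(\bx,g,\xi)\mapsto(\bx^{-1}g,g,\xi)
$$
is smooth of relative dimension $\dim G$. The pull-back of $(\nabla'\boxtimes K)[\dim G]$ by this map is also the pull-back of $(\nabla_{w_0,L}\otimes K)[2d]$ along $\bG\rightarrow\bY$. Hence $\nabla_{w_0,L}\otimes K$ is perverse. As $p$ is affine, $\calA_L(K)\in\calD^{\geq0}$.

\medskip

It remains to show that $\calA_{\calL_{\chi,\bullet}}(K)\in\calD^{\leq0}$.

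\medskip

\emph{Step 2: reduction to costalks.} Let $f:G\rightarrow G'=G_{\rm ad}\times G/[G,G]$ be the natural central isogeny. It is a composite of a finite \'etale map and a universal homeomorphism, and so is the induced map $\bY\rightarrow\bY'$. Base change and the projection formula show that $\calA_{f^*L}(K)$ is the pull-back of $\calA_L(f_!K)$ along the latter map. This pull-back and $f_!$ are $t$-exact. By \S\ref{tori}(b), we may therefore assume that $G$ is as in \S\ref{wonderful}.

Let $j:\bY\times G\times X\rightarrow\bY\times\oG\times X$ be the inclusion, let $\overline p$ be the projection of the target to $\bY\times X$, and put
$$
M_m=j_!(\nabla_{w_0,\calL_{\chi,m}}\otimes K).
$$
As $\overline p$ is proper, $\calA_{\calL_{\chi,m}}(K)=\overline p_*M_m$. This is a successive extension of the complexes $(\overline p\,i_O)_*\,i_O^!M_m$, where $O$ runs over the finitely many $\bB$-orbits in $\oG$. The map $\overline p\,i_O$ is a locally trivial fibration with fiber $O$. It is affine, because $O$ is an orbit of a connected solvable group. By Artin's theorem, it is enough to prove that
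\begin{equation}\label{goal}
i_O^!M_\bullet\in\calD^{\leq0}\quad\text{for every }O.
\end{equation}

\medskip

\emph{Step 3: passage to the toric chart.} Let $Z$ be the $\bG$-orbit containing $O$. By Lemma \ref{orbits}, some $u$ raises $O$ to $O_Z$. Let $\bnu$ lift $u$, let $\kappa$ be the corresponding bundle, and put
$$
C_m=i_{O_Z}^!R^!_\bnu M_m\simeq i_{O_Z}^!\,j_!\big(R^!_\bnu\nabla_{w_0,\calL_{\chi,m}}\otimes K\big).
$$
We claim that $C_\bullet\in\calD^{\leq0}$ and that each $C_m$ is constant along $\kappa$. Granting this, Lemma \ref{costalk} gives $C_\bullet\simeq\kappa^*i_O^!M_\bullet[l(u)]$. Since $\kappa^*[l(u)]$ is $t$-exact and faithful on perverse sheaves, (\ref{goal}) follows.

We can compute $C_m$ inside the open subset $\Sigma^0\times X$, where $\Sigma^0=\Sigma_{\oG{}^0}$. The part of $\Sigma^0$ lying over $G$ is $\Sigma_{w_0}$. By (W1), the map $\tau_{w_0}$ extends to $\tau:\Sigma^0\rightarrow\oT$, and $\Sigma_{O_Z}$ is the preimage of a $T$-orbit. By Lemma \ref{bigcell}, either all the $C_m$ vanish, and there is nothing to prove, or
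\begin{equation}\label{Cm}
C_m\simeq i_{O_Z}^!\,j_!\big(\tau^*\calL_{\chi',m}\otimes K[\dim\bY]\big).
\end{equation}
Choose a toric chart $\mathbb{A}^r\subset\oT$ containing the orbit. Its coordinates $f_1,\dots,f_r$ form a basis of $X^*(T)$. We number them so that the orbit is given by $f_1=\cdots=f_e=0$ and $f_{e+1}\cdots f_r\neq0$.

Apply Lemma \ref{boundary} to the functions $f_1\circ\tau,\dots,f_e\circ\tau$, on the part of the preimage of the chart where the remaining coordinates are invertible. Take for $P$ the perverse sheaf $\tau^*\calL_{\chi'}\otimes K[\dim\bY]$. The remaining Jordan blocks are local systems on this open set and can be taken outside $i_{O_Z}^!j_!$. By \S\ref{tori}(a), we obtain $C_\bullet\in\calD^{\leq0}$.

\medskip

\emph{Step 4: constancy along $\kappa$.} Since constancy is stable under extensions, we may replace $\calL_{\chi',m}$ by $\calL_{\chi'}$ in (\ref{Cm}). Call the result $C$. We may also work over one translate $\Omega$ of $\oG{}^0$ by an element of $\bG$, because these translates cover $\oG$. Let $\tau_\Omega:\Omega\rightarrow\oT$ be the corresponding translate of the projection $\oG{}^0\rightarrow\oT$.

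The components of $\oG\setminus G$ are $\bG$-stable. So for each character $f$ of $T$, the rational functions $f\circ\tau$ and $f\circ\tau_\Omega$ have the same divisor on the smooth variety $\Sigma^0\cap(\bY\times\Omega)$. Hence $\tau=\varphi\cdot\tau_\Omega$ for a morphism $\varphi$ from this variety to $T$. The projection $\pr:\Sigma^0\rightarrow\oG$ is smooth. Therefore
$$
C\simeq\varphi^*\calL_{\chi'}\otimes\pr^*C'[\dim\bY],
$$
where $C'$ is the $!$-restriction to $(Z\cap\Omega)\times X$ of the extension by zero of $\tau_\Omega^*\calL_{\chi'}\otimes K$.

On $\Gamma$, the map $\pr$ factors through $\kappa$. So does $\varphi$, since $\kappa$ is a bundle of affine spaces over a reduced base and every morphism from an affine space to a torus is constant. Thus $C$ is a pull-back by $\kappa$, which proves the claim.
\end{proof}

\subsection{Conservativity}

\begin{proof}[Proof of Theorem \ref{horo}(2) and (3)]
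The complex $\calA_{\calL_{\chi,m}}(K)$ is a successive extension of copies of $\calA_\chi(K)$, so (ii) implies (i). Conversely, suppose that $\calA_\chi(K)\neq0$, and let $a$ be the lowest degree in which it has perverse cohomology. For $L=\calL_{\chi,m}/\calL_\chi$ we have $\calA_L(K)\in\calD^{\geq a}$. So $\pH^a\calA_\chi(K)$ injects into every $\pH^a\calA_{\calL_{\chi,m}}(K)$, and $\HH^a_\chi(K)\neq0$.

Take $\dot1=1$. By (\ref{nabla}) and \S\ref{inter},
$$
\calA_\chi(K)\simeq R^*_{(\dot w_0,1)}\,p_!(\nabla_{1,\calL_\chi}\otimes K).
$$
Up to shift, the stalks of $p_!(\nabla_{1,\calL_\chi}\otimes K)$ are the complexes in (\ref{integral}). By Proposition \ref{invert}, (ii) is equivalent to (iii).

For (3) we may take $X$ to be a point. Theorem \ref{mellin}, applied to the direct image of $(b\mapsto xby)^*K$ along $B\rightarrow T$, gives $R\Gamma_c(xUy,K)=0$ for all $x,y\in G$. We finish with the argument of \cite{MV}. Let ${\rm Spr}$ be the Springer sheaf, the shifted direct image of the constant sheaf under $G\times^BU\rightarrow G$. Up to shift, the stalk of ${\rm Spr}\star K$ at $g$ is the cohomology of a complex on $G/B$ whose stalk at $xB$ is $R\Gamma_c(xUx^{-1}g,K)$. Hence ${\rm Spr}\star K=0$. The skyscraper sheaf at $1$ is a direct summand of ${\rm Spr}$, so $K=0$.
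\end{proof}

\section{Convolution with invariant complexes}

Throughout this section $\Phi\in\dcb(G)$ is invariant. For $M\in\dcb(Y\times S)$ and $Q\in\dcb(Y)$, invariance gives
\begin{equation}\label{central}
(\Phi\star M)\circ Q\simeq M\circ(\Phi\star Q).
\end{equation}

\subsection{Monodromic complexes}

\begin{proposition}\label{mono}
Suppose that $\Phi\star\Delta_\chi\in\calD^{\leq b}$ for all $\chi$. Then $\Phi\star M\in\calD^{\leq b}$ for every monodromic perverse sheaf $M$ on $Y\times S$.
\end{proposition}

\begin{proof}
We may assume that $M$ is $\chi$-equivariant. Put $Q=\Phi\star R^!_{\dot w_0}\delta_\chi$. Then $\pi^*Q[d]\simeq\Phi\star\Delta_{\chi'}\simeq\Delta_{\chi'}\star\Phi$ for some $\chi'$. So $Q$ lies in $\calD^{\leq b}$ and is equivariant for left translations by $U$. It is also equivariant for a character of $T$ on the right. Its restriction to each cell $BwB/U$ is therefore a sum of shifts of a Kummer system. Hence $Q$ is a successive extension of objects $R^!_\nu\delta_\eta[i]$ with $i\geq-b$.

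The lengths add up in $\dot w_0^{-1}=(\dot w_0^{-1}\nu)\nu^{-1}$. By Proposition \ref{invert}, we get $R^*_{\dot w_0^{-1}}R^!_\nu\simeq R^*_{\dot w_0^{-1}\nu}$ on monodromic complexes. It follows that $\Phi\star\delta_\chi\simeq R^*_{\dot w_0^{-1}}Q$ is a successive extension of objects $R^*_{\nu'}\delta_\eta[i]$ with $i\geq-b$.

By (\ref{central}), the complex $(\Phi\star M)\circ\delta_\chi$ is then a successive extension of the objects
$$
M\circ R^*_{\nu'}\delta_\eta[i]\simeq R^*_{\nu'}(M\circ\delta_\eta)[i].
$$
These lie in $\calD^{\leq b+r}$, by (\ref{circ1}) and the right $t$-exactness of $R^*_{\nu'}$. Finally $\Phi\star M$ is $\chi$-equivariant, so $(\Phi\star M)[-r]$ is a direct summand of $(\Phi\star M)\circ\delta_\chi$ by (\ref{circ2}).
\end{proof}

\subsection{The amplitude of convolution}

\begin{proof}[Proof of Theorem \ref{criterion}]
Clearly (1) implies (2). To get (3) from (2), take for $K$ the skyscraper sheaf at $1$, and then $\Delta_\chi$.

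Assume (3) and let $K\in\calM(V)$. The action map is affine, so $\Phi\star K\in\calD^{\geq a}$. It is also smooth, surjective, and equivariant for the action of $G$ on the first factor of $G\times V$. Pulling back along it, we reduce the upper bound to the case $V=G\times X$.

By (\ref{commute}) and (\ref{ss}) there is a spectral sequence
$$
\pH^s\big(\Phi\star\HH^t_\chi(K)\big)\Longrightarrow\HH^{s+t}_\chi(\Phi\star K).
$$
The terms with $t\neq0$ vanish by Theorem \ref{horo}(1). The system $\HH^0_\chi(K)$ consists of monodromic perverse sheaves on $Y\times S$, with $S=Y\times X$. So the terms with $s>b$ vanish by Proposition \ref{mono}. For $i>b$ and every $\chi$, we conclude that
$$
\HH^0_\chi\big(\pH^i(\Phi\star K)\big)\simeq\HH^i_\chi(\Phi\star K)=0.
$$
By Theorem \ref{horo}(3), $\pH^i(\Phi\star K)=0$.
\end{proof}

Condition (3) takes a simple form when $\pi_!\Phi$ is supported on $B/U=T$.

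\begin{corollary}\label{supported}
Suppose that $\pi_!\Phi$ is the extension by zero of $A\in\dcb(T)$. Put $E_\chi=R\Gamma_c(T,A\otimes\calL_\chi^{-1})$.

\noindent (1) If $\Phi$ is perverse, then convolution with $\Phi$ is $t$-exact on all $G$-varieties if and only if every $E_\chi$ is concentrated in degree $0$.

\noindent (2) For $K\in\dcb(G)$, we have $\calA_\chi(\Phi\star K)=0$ if and only if $\calA_\chi(K)=0$ or $E_{w_0(\chi)^{-1}}=0$.
\end{corollary}

\begin{proof}
The complex $\Phi\star\delta_\chi$ is the convolution of $\pi_!\Phi$ with $\calL_\chi[r]$ for the right action of $T$. So $\Phi\star\delta_\chi\simeq\delta_\chi\otimes E_\chi$. Applying $R^!_{\dot w_0}$ gives $\Phi\star\Delta_{\chi'}\simeq\Delta_{\chi'}\otimes E_\chi$, where $\chi\mapsto\chi'$ is a bijection. Now (1) follows from Theorem \ref{criterion}.

If $M$ is $\eta$-equivariant, then (\ref{circ2}) and (\ref{central}) give
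$$
(\Phi\star M)\otimes R\Gamma_c(T,\Q)\simeq M\otimes R\Gamma_c(T,\Q)\otimes E_\eta.
$$
The complex $M=\calA_\chi(K)$ is $w_0(\chi)^{-1}$-equivariant in its first variable. So (2) follows from (\ref{commute}).
\end{proof}

\section{Exotic Fourier transform}

\subsection{The kernel}\label{kernel}

Let $\Ind_T^G:\dcb(T)\rightarrow\dcb(G)$ be pull-back to the Grothendieck--Springer resolution, followed by direct image and the shift $[2d]$. It is $t$-exact and its values are invariant complexes. A $W$-equivariant structure on $A$ gives an action of $W$ on $\Ind_T^G(A)$, see \cite[\S 6.2]{LL}. For $W$-equivariant $A$, put
$$
\calI(A)=\Ind_T^G(A\otimes{\rm sgn})^W.
$$
This functor commutes with $\iota^*$ and with Verdier duality. The sign is chosen so that $\calI({\bf 1})={\bf 1}$, where ${\bf 1}$ denotes the skyscraper sheaf at the identity.

A $W$-equivariant complex $A$ on $T$ is \emph{central} if the reflection $s_\alpha$ acts trivially on $H^*_c(T,A\otimes\calL_\chi)$ whenever $(\alpha^\vee)^*\calL_\chi$ is trivial. The central complexes form a triangulated subcategory which is stable under convolution \cite[\S 2.1]{BD}. The vanishing theorem is the following statement. We use the form and the sign convention of \cite[\S 1.3]{BD}.

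\begin{theorem}[\cite{C2,BITV,BD}]\label{vanishing}
If $A$ is central, then $\pi_!\calI(A)$ is the extension by zero of $A$ from $B/U$ to $G/U$. If $A$ and $A'$ are central, then $\calI(A\star A')\simeq\calI(A)\star\calI(A')$.
\end{theorem}

As in \cite[\S 6.3]{LL}, choose a homomorphism $w\mapsto w'$ from $W$ to the symmetric group $S_n$ such that $\lambda_{w'(i)}=w(\lambda_i)$. Put
$$
A_\psi=\rho_!\big(\calL_\psi[1]\boxtimes\cdots\boxtimes\calL_\psi[1]\big).
$$
We make this complex $W$-equivariant by permuting the factors with the Koszul sign rule, which contributes the sign of $w'$. The equivariant perverse sheaf $\Phi^T_\rho$ of \cite[\S 6.3]{LL} is $A_\psi\otimes{\rm sgn}$, so that
$$
\Phi^G_\rho=\calI(A_\psi).
$$
Only the $W$-stable family of weights of $\rho^\flat$ is used in this construction and below. By the K\"unneth formula,
\begin{equation}\label{gauss}
R\Gamma_c(T,A_\psi\otimes\calL_\chi)\simeq\bigotimes_{i=1}^nR\Gamma_c(\Gm,\calL_\psi[1]\otimes\lambda_i^*\calL_\chi).
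\end{equation}
Each factor is a line in degree $0$, the cohomology underlying a Gauss sum. An element of $W$ that fixes $\chi$ only permutes equal factors, so it acts trivially. Hence $A_\psi$ is central, as observed by Chen \cite[\S 1.2]{C2}.

\subsection{Braverman--Kazhdan conjecture}

\begin{proof}[Proof of Theorem \ref{exact}]
The complex $\Phi^G_\rho$ is perverse and invariant. By Theorem \ref{vanishing}, Corollary \ref{supported} applies to it with $A=A_\psi$. By (\ref{gauss}), every $E_\chi$ is a line in degree $0$. So convolution with $\Phi^G_\rho$ is $t$-exact on every $G$-variety.

If $\Phi^G_\rho\star K=0$, then $\calA_\chi(K)=0$ for all $\chi$ by Corollary \ref{supported}(2), and $K=0$ by Theorem \ref{horo}(3). An exact functor that kills no non-zero object is faithful.
\end{proof}

Let $\Phi^{G,*}_\rho$ be defined like $\Phi^G_\rho$, with $\rho_*$ in place of $\rho_!$. It is the Verdier dual of $\calI(A_{\overline\psi})$. Following \cite{BK2}, call $\rho^\flat$ \emph{good} if some character of $G$ pairs positively with every $\lambda_i$. In that case $\Phi^{G,*}_\rho\simeq\Phi^G_\rho$ by \cite[Theorem 4.2(3)]{BK2}. Dualizing Theorem \ref{exact} gives the second half of \cite[Conjecture 1.8]{BK2}.

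\begin{corollary}\label{star}
For every $\rho^\flat$, the functor $K\mapsto\act_*(\Phi^{G,*}_\rho\boxtimes K)$ is $t$-exact. If $\rho^\flat$ is good, convolution with $\Phi^G_\rho$ is $t$-exact both with and without compact support.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{sums}]
Let $K$ be the extension by zero of the sheaf $\Q[v]$ on $V$. It lies in $\calD^{\leq0}$ and has weights $\leq v$. The kernel $\Phi^G_\rho$ has weights $\leq n+2d$. By Theorem \ref{exact} and \cite[3.3.1]{De}, the complex $K'=\calF^G_{\rho,\psi}(K)$ lies in $\calD^{\leq0}$ and has weights $\leq v+n+2d$. Up to sign, its characteristic function is the sum to be estimated.

Let $Z_j$ be the union of the supports of the ordinary cohomology sheaves $\mathcal{H}^iK'$ with $i\geq j-\dim G$. Since $K'\in\calD^{\leq0}$, we have ${\rm codim}\,Z_j\geq j$. Outside $Z_{j+1}$ only the degrees $i\leq j-\dim G$ occur. The weights there are at most $v+n+2d+j-\dim G=v+n-r+j$. Take for $C$ a bound for the total dimension of the stalks of $K'$.
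\end{proof}

\subsection{The inversion formula}

\begin{proof}[Proof of Theorem \ref{inversion}]
By Theorem \ref{horo}(2), a complex $K$ is $\rho$-negligible if and only if $\HH^*_\chi(K)=0$ for all $\rho$-regular $\chi$. By Theorem \ref{horo}(1), $\calN_\rho$ is thus the common kernel of a family of exact functors, hence a Serre subcategory. The same theorem shows that the perverse cohomology sheaves of a $\rho$-negligible complex are $\rho$-negligible.

The set of $\rho$-regular characters is stable under $W$ and under inversion. So $\iota^*$ preserves $\calN_\rho$, by (\ref{integral}). Convolution with $\calI(A_\psi)$ or $\calI(A_{\overline\psi})$ preserves it by Corollary \ref{supported}(2).

By (\ref{gauss}), a zero weight only contributes a line on which $W$ acts trivially. So we may assume that all the $\lambda_i$ are non-zero. The complex $\iota^*A_\psi$ is central, since it is the complex attached to the weights $-\lambda_i$. Invariance and Theorem \ref{vanishing} give
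$$
\calF^G_{\rho,\overline\psi}\,\calF^G_{\rho,\psi}(K)\simeq\calI(A_{\overline\psi}\star\iota^*A_\psi)\star K.
$$
We have $A_{\overline\psi}\star\iota^*A_\psi\simeq\rho_!(P^{\boxtimes n})$ equivariantly, where $P=\calL_{\overline\psi}[1]\star\iota^*\calL_\psi[1]$ is a complex on $\Gm$. The stalk of $P$ at $x$ is the compactly supported cohomology of $\calL_\psi((1-x)y)[2]$ over $y\in\Gm$. Comparing with the cohomology over $y\in\mathbb{A}^1$ gives a distinguished triangle
\begin{equation}\label{P}
\Q[1]\longrightarrow P\longrightarrow{\bf 1}\longrightarrow.
\end{equation}
The second arrow induces an isomorphism on $R\Gamma_c(\Gm,-\otimes\calL_\eta)$ for every $\eta\neq1$.

Its $n$-th external power is $S_n$-equivariant, so we obtain a $W$-equivariant morphism $A_{\overline\psi}\star\iota^*A_\psi\rightarrow{\bf 1}$. Let $A'$ be the cone. It is central, and $R\Gamma_c(T,A'\otimes\calL_\chi)=0$ for all $\rho$-regular $\chi$. Applying $\calI$ and convolving with $K$, we get a functorial morphism
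$$
\calF^G_{\rho,\overline\psi}\,\calF^G_{\rho,\psi}(K)\longrightarrow K
$$
with cone $\calI(A')\star K$. This cone is $\rho$-negligible, by Theorem \ref{vanishing} and Corollary \ref{supported}(2). If $K$ is perverse, the kernel and the cokernel of the morphism therefore lie in $\calN_\rho$. Exchanging $\psi$ and $\overline\psi$ completes the proof.
\end{proof}

\begin{remark}\label{sharp}
(1) Passing to a quotient is necessary in Theorem \ref{inversion}. Take $G=\Gm$ with the single weight $1$, and let $j:\Gm\rightarrow\mathbb{A}^1$ be the inclusion. Then $\calF^G_{\rho,\psi}(K)$ is the restriction to $\Gm$ of the Fourier--Deligne transform of $j_!K$. If it were ${\bf 1}$, that transform would be punctual. Then $j_!K$ would be a non-zero shifted local system on $\mathbb{A}^1$, which is absurd. In this example $\calN_\rho$ consists of the shifted unipotent local systems.

(2) The last assertion of Corollary \ref{star} can fail if $\rho^\flat$ is not good. For $G=\Gm$ and the weights $1,-1$, the kernel $\Phi^G_\rho$ is a translate of the sheaf $P$ in (\ref{P}). So $H^{-1}(\Gm,\Phi^G_\rho)\neq0$, and $\act_*(\Phi^G_\rho\boxtimes\Q[1])$ is not perverse.
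\end{remark}

\section{Appendix A}

We prove Proposition \ref{invert}. The functor $R^*_{\nu^{-1}}$ is right adjoint to $R^!_\nu$. It is enough to show that the unit $M\rightarrow R^*_{\nu^{-1}}R^!_\nu M$ is an isomorphism for all $\nu$ and all $\chi$-equivariant $M$. Indeed, Verdier duality exchanges $R^!_\nu$ and $R^*_\nu$, and so gives the other composite. We may assume that $\nu$ lifts a simple reflection $s$. Let $P_s=B\cup BsB$.

\medskip

\emph{Step 1: compatibility with parameters.} The variety $\overline{Y}_\nu=\{(xU,yB)\,|\,x^{-1}y\in P_s\}$ is a $\mathbb{P}^1$-bundle over $Y$. The natural map $j:Y_\nu\rightarrow\overline{Y}_\nu$ identifies $Y_\nu$ with the complement of the divisor $D=\{xB=yB\}$. Both $\overline{Y}_\nu$ and $D$ are smooth over $G/B$ through the second coordinate.

Over an open subset $V$ of $G/B$ that trivializes $Y\rightarrow G/B$, we can write $M=M_0\boxtimes\calL_\chi$ with $M_0\in\dcb(V\times S)$. Then $p_2^*M=M_0\otimes t^*\calL_\chi$ for a $T$-valued function $t$. Near $D$, this function is the product of a regular $T$-valued function and $\lambda(h)$, where $\lambda$ is a cocharacter and $h$ is a local equation of $D$. The K\"unneth formula gives
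\begin{equation}\label{kunneth}
j_*p_2^*M\simeq M_0\otimes j_*t^*\calL_\chi.
\end{equation}
Now $R^*_\nu M$ is the shifted direct image of $j_*p_2^*M$ under a proper map. So on equivariant complexes, $R^*_\nu$ commutes with $f^*$, $f_!$ and tensor products in the parameter variables, through the natural base change morphisms. The same holds for $R^*_{\nu^{-1}}$, and the unit is compatible with these operations.

\medskip

\emph{Step 2: reduction to $\delta_\chi$.} By (\ref{circ2}), $M$ is a direct summand of a shift of $M\circ\delta_\chi$. The latter is obtained by the operations of Step 1 from the family of translates of $\delta_\chi$, a complex on $Y\times G$ with parameter in $G$. The unit for this family can be tested one parameter at a time. So we may assume that $S$ is a point and $M=\delta_\chi$.

\medskip

\emph{Step 3: computation.} The complex $R^*_{\nu^{-1}}R^!_\nu\delta_\chi$ is supported on $P_s/U$. By (\ref{kunneth}), its stalk at $xU$ is $R\Gamma(P_s/B,\mathcal{G})[r+2]$. Here $\mathcal{G}$ is obtained from a tame rank one local system on the complement of the points $B$ and $xB$ in $P_s/B\simeq\mathbb{P}^1$. It is extended by zero at $B$, and by $j_*$ at $xB$ if $xB\neq B$.

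If $xB\neq B$, we have a Kummer system on $\Gm$ with one extension of each kind, and the cohomology vanishes. If $xB=B$, the local system is trivial on $\mathbb{A}^1$, and the cohomology is a line in degree $2$. Thus $R^*_{\nu^{-1}}R^!_\nu\delta_\chi$ is a $\chi$-equivariant sheaf of rank one on $B/U$, placed in degree $-r$. The unit is non-zero, because it is adjoint to the identity of $R^!_\nu\delta_\chi\neq0$. It is therefore an isomorphism.\qed

\end{document}
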